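\documentclass[12pt,a4paper,leqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Map}{\operatorname{Map}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\uMU}{\underline{\mathrm{MU}}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Osm}{\Omega_{\mathrm{sm}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
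\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{quest}[thm]{Question}

\title{Algebraic cobordism of commutative Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the algebraic cobordism ring, in the sense of Annala, of every commutative complex Banach algebra: it is the even complex cobordism ring of the maximal ideal space. This is the counterpart for cobordism of the theorems of Swan and Novodvorskii on $K_0$. It holds with integer coefficients and without regularity or finiteness assumptions. As a consequence, the Chow cohomology of such an algebra is Totaro's ring $\Zb\otimes_{\Lb}\MU^{2*}$. The proof uses a moving lemma that makes cycles finite, the homotopy type of the moduli of finite quasi-smooth schemes, and an Oka principle deduced from line bundles on relative curves.
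\end{abstract}

\tableofcontents

\section{Introduction}

Algebraic cobordism is meant to play in algebraic geometry the part that complex cobordism plays in topology. For $K$-theory the corresponding analogy is a theorem. Swan \cite{Swa62} identified the group $K^0(X)$ of a compact Hausdorff space with $K_0$ of the ring $C(X)$ of continuous functions. Novodvorskii \cite{Nov} showed, more generally, that $K_0$ of a commutative Banach algebra is $K^0$ of its maximal ideal space. The topological theory is therefore a special case of the algebraic one. For cobordism there is a comparison map on smooth complex varieties, which underlies Totaro's refinement of the cycle class \cite{Tot}, but it is far from being an isomorphism.

To ask for more, one needs cobordism of rings that are neither regular nor of finite type. The theory of Levine and Morel \cite{LM} was recast in derived geometry by Lowrey and Sch\"urg \cite{LS}, and Annala extended it to a cohomology theory of singular schemes \cite{AnnBiv,AnnChern,AnnPre}. His base independent presentation \cite{AnnBase} attaches to a ring $A$ a graded ring $\Omega^*(A)$, generated by projective quasi-smooth derived $A$-schemes. This ring is hard to compute outside the smooth case. Annala's Conner--Floyd and Riemann--Roch theorems describe two of its quotients in terms of $K_0$. There is also a homotopical theory for singular schemes \cite{AHI}, which is not defined by cycles, and recent computations such as \cite{CD} concern regular local rings. Here we determine the whole ring $\Omega^*(A)$ for every commutative Banach algebra.

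\subsection{Summary of results}

Our main result is the following.

\begin{thm*}[Theorem \ref{MainThm}]
Let $A$ be a commutative complex Banach algebra with maximal ideal space $X$. Topological realization is an isomorphism of graded rings
$$\Omega^*(A)\xrightarrow{\ \cong\ }\MU^{2*}(X).$$
\end{thm*}

\noindent The problem of recovering topological invariants of $X$ from the algebra $A$ is classical; see \cite{Tay}. The answers for $H^0$, $H^1$, $H^2$ and $K$-theory exploit classifying spaces built from homogeneous complex manifolds, to which Grauert's Oka principle applies. We know of no such model for cobordism. Even the case $A=C(X)$ needs a different argument, and it gives an algebraic description of complex cobordism classes.

\begin{thm*}[Theorem \ref{SwanThm}]
Let $X$ be a finite simplicial complex and let $n>0$. Then $\MU^{2n}(X)$ is the set of concordance classes of finite quasi-smooth derived $C(X)$-algebras of virtual codimension $n$.
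\end{thm*}

One motivation for \cite{AnnBase} is the search for a Chow cohomology of singular schemes, with $\Zb\otimes_\Lb\Omega^*$ as a candidate. Our third result computes this ring.

\begin{cor*}[Corollary \ref{ChowCor}]
For $A$ and $X$ as in the main theorem, the Chow cohomology rings of $A$ defined by Annala and by Fulton \cite{Ful75} are both isomorphic to $\Zb\otimes_\Lb\MU^{2*}(X)$.
\end{cor*}

\noindent It follows that every topological cycle class on smooth affine complex varieties factors through Totaro's (Corollary \ref{TotaroCor}).

The proof has three parts. Section \ref{FiniteSect} shows that classes of positive degree are combinations of finite cycles, and hence come from smooth varieties. We take from Chen and Ding \cite[Theorem 3.1]{CD} the idea of lowering fibre dimension by cutting a blow up, and from Koll\'ar and Voisin \cite{KV} the use of a Grassmannian to extend a normal bundle.

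Section \ref{SwanSect} treats $C(X)$. It combines the description of the infinite loop spaces of $\MGL$ in \cite{EHKSY} with evaluation on topological simplices, in the manner of Friedlander and Walker \cite{FW}.

Section \ref{BanachSect} passes from holomorphic to continuous functions by adjoining one function at a time. At each step the cokernel on Chow groups has bounded exponent, by the Oka principle for $K_0$. It is also divisible, by an argument with Picard groups of relative curves modelled on the rigidity theorems of Suslin \cite{Sus} and Gabber \cite{Gab92}. So it vanishes.

Grauert's theorem on vector bundles is thus an input, and we do not reprove the statement about $K_0$. Nor do we settle the comparison of $\Omega^*$ with the theory of \cite{AHI} on general singular schemes, or the localization problem for the bordism groups of \cite{AnnBase}.

\subsection{Conventions}

Rings are commutative unital $\Cb$-algebras. A \emph{smooth variety} is a smooth quasi-projective $\Cb$-scheme, possibly disconnected. An algebra is \emph{ind-smooth} if it is a filtered colimit of smooth algebras. A surjection $R\to R/I$ is \emph{henselian} if $(R,I)$ is a henselian pair. Points of smooth affine schemes lift along such surjections \cite{Elk,Stacks}. An \emph{\'etale neighbourhood} of a morphism $T\to S$ of affine schemes is an affine \'etale $S$-scheme with a lift of the morphism. The projective bundle $\Pb(E)$ parametrizes lines in $E$.

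The Lazard ring $\Lb$ is graded in degrees $\le0$ and identified with $\MU^{2*}(pt)$. The $\Lb$-algebra $\Zb$ is $\Lb/\Lb^{<0}$. We write $\uMU_j=\Omega^\infty\Sigma^j\MU$. For $X$ compact Hausdorff, $\MU^j(X)=[X,\uMU_j]$; this functor turns cofiltered limits into colimits. Ordinary cohomology of compact spaces is sheaf cohomology.

\section{Background}

\subsection{Algebraic cobordism of rings}

Let $Y$ be a quasi-projective derived $\Cb$-scheme. A \emph{cycle of codimension $n$} on $Y$ is a projective quasi-smooth morphism $V\to Y$ of relative virtual dimension $-n$. The classes $[V]$ of such cycles generate $\Omega^n(Y)$. We use the following facts from \cite{AnnBiv,AnnChern,AnnPre,AnnBase}.

\begin{enumerate}[({A}1)]
\item $\Omega^*$ is a presheaf of graded $\Lb$-algebras. It has pushforwards $f_!$ along projective quasi-smooth morphisms, satisfying base change and the projection formula. The Euler class $e(E)$ of a vector bundle is the class of the derived zero locus of any section, and it is multiplicative in exact sequences. Euler classes of line bundles are nilpotent and obey the universal formal group law $F$. Pullback to a flag bundle is injective.

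\item Let $D$ be a cycle on $\Pb^1\times Y$ whose fibre over $\infty$ is a sum $D_1+D_2$ of virtual Cartier divisors, and let $D_0$ be its fibre over $0$. Then
$$[D_0]=[D_1]+[D_2]-[\Pb_{D_1\cap D_2}(\Oc(D_1)\oplus\Oc)].$$

\item On a smooth variety $S$, the ring $\Omega^*(S)$ is that of Levine and Morel. Hence, by \cite{LM}, we have $\Zb\otimes_\Lb\Omega^*(S)=\CH^*(S)$ and $\Omega^j(S)=0$ for $j>\dim S$. A class vanishing on an open subset is a combination of classes of smooth varieties mapping to the complement. If $S$ is connected, $\Omega^*(S)=\Lb\cdot1+\Lb\cdot\Omega^{>0}(S)$.
\end{enumerate}

For an arbitrary ring $A$ we put
$$\Omega^*(A)=\colim_B\Omega^*(\Spec B),$$
where $B$ runs through the finitely generated subalgebras. This functor commutes with filtered colimits. For $R$ ind-smooth we write $\CH^*(R)=\Zb\otimes_\Lb\Omega^*(R)$, which is a filtered colimit of usual Chow rings.

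\begin{lem}\label{RealLem}
For quasi-projective $\Cb$-schemes $Y$ there are natural homomorphisms of $\Lb$-algebras
$$\Omega^*(Y)\to\MGL^{2*,*}(Y)\to\MU^{2*}(Y(\Cb)).$$
The first is an isomorphism when $Y$ is smooth.
\end{lem}
\begin{proof}
The second map is Betti realization \cite{Ayo}. The bivariant groups of $\MGL$, with the fundamental classes of \cite{DJK,Kha}, form a stably oriented additive bivariant theory. By the universal property of $\Omega^*$ \cite{AnnPre}, the first map exists once we check the section, formal group law and snc axioms.

Let $Z\subset W$ be the derived zero locus of a section of a line bundle $L$. By base change from the zero section, its fundamental class is the first Chern class of $L$ with supports in $Z$. This gives the first two axioms. A Chern class with supports is pulled back along the map $W/(W\setminus Z)\to\Pb^\infty$ that classifies $L$ with its trivialization. So the formal group law also holds with supports. Applied to an snc divisor $\sum n_iD_i$, this identity is the snc axiom.

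For smooth $Y$ the first map sends a smooth cycle to its fundamental class, so it is the isomorphism of \cite{Lev}.
\end{proof}

Let $A$ be a Banach algebra with maximal ideal space $X$. A finitely generated subalgebra $B$ determines a continuous map $X\to(\Spec B)(\Cb)$. Lemma \ref{RealLem} therefore defines the \emph{topological realization}
$$t:\Omega^*(A)\to\MU^{2*}(X).$$
We use the letter $t$ for all maps of this kind.

\subsection{Finite quasi-smooth schemes}

Fix $n>0$. For a ring or simplicial ring $R$, let $\Fc(R)=\Fc_n(R)$ be the $\infty$-groupoid of finite quasi-smooth derived $R$-schemes of relative virtual dimension $-n$. It is a commutative monoid under disjoint union.

\begin{lem}\label{KanLem}
The functor $\Fc$ commutes with filtered colimits, and with fibre products $R_1\times_{R_0}R_2$ along two surjections. It is left Kan extended from smooth $\Cb$-algebras.
\end{lem}
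\begin{proof}
The first assertion holds because the objects are finitely presented. The second is gluing along closed immersions \cite[Sections 16.2--16.3]{SAG}. By Mathew's criterion \cite[Proposition A.0.1]{EHKSY}, a functor with these two properties is left Kan extended from smooth algebras if it takes henselian surjections to maps that are surjective on $\pi_0$.

So let $R\to R_0$ be a henselian surjection and let $V_0\in\Fc(R_0)$. Embed $V_0$ in $\Ab^N_{R_0}$. Its conormal bundle is pulled back from a smooth affine variety $G$ of idempotent matrices. Since $V_0$ is affine, its conormal bundle in $\Ab^N_{R_0}\times G$ is the direct sum of the previous one and the pullback of $\Omega^1_G$. It is therefore the restriction of a bundle $\Ec^\vee$ on $G$.

Lift this identification to a map from $\Ec^\vee$ to the fibre of $\Oc\to\Oc_{V_0}$. We get a section $s_0$ of $\Ec$ and a closed immersion of $V_0$ into the derived zero locus $Z(s_0)$. Its cotangent complex vanishes, so $V_0$ is open and closed in $Z(s_0)$. Now lift $s_0$ to a section $s$ over $R$. By Zariski's main theorem and the lifting of idempotents in integral $R$-algebras \cite[Tag 09XD]{Stacks}, $V_0$ lifts to a finite open and closed part of $Z(s)$.
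\end{proof}

\begin{thm}[\cite{EHKSY}]\label{EHKSYThm}
For $n>0$, the restriction of $\Fc_n$ to smooth varieties is motivically equivalent to $\Omega^\infty\Sigma^{2n,n}\MGL$, compatibly with sums. \qed
\end{thm}

\subsection{Banach algebras and polynomially convex sets}

Let $K\subset\Cb^N$ be compact and polynomially convex, and let $\Oc(K)$ be the ring of germs of holomorphic functions along $K$. An \emph{\'etale neighbourhood of $K$} is an affine \'etale $Z\to\Ab^N$ with a continuous section over $K$. Such a section extends uniquely to a holomorphic germ, so it is the same as a lift of $\Spec\Oc(K)\to\Ab^N$. We need four facts.

\begin{enumerate}[({B}1)]
\item Let $W\to S$ be an \'etale morphism of affine schemes of finite type, $A$ a Banach algebra, and $w\in W(A)$. Every point of $S(A)$ close enough to the image of $w$ lifts to a point close to $w$. This is the implicit function theorem, applied to equations for $W$ with invertible Jacobian.

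\item By the Oka--Weil theorem, $\Oc(K)$ is a filtered colimit of Banach algebras in which polynomials are dense. By Grauert's theorem \cite{Gra}, $K_0(\Oc(K))=K^0(K)$. If $N$ elements generate a dense subalgebra of a Banach algebra $A$, they identify its maximal ideal space with a polynomially convex $K$. The functional calculus then gives a homomorphism $\Oc(K)\to A$ over $C(K)$, which takes the coordinates to the given elements \cite[Chapter III]{Hor}.

\item If $Z$ is an \'etale neighbourhood of $K$, then $\Oc(K)$ is ind-smooth over $\Oc(Z)$. It suffices to see this when $K$ is a compact polynomial polyhedron. In that case $\Oc(K)$ is Noetherian \cite{Fri}, and its completions at maximal ideals are those of the excellent ring $\Oc(Z)$. So $\Oc(Z)\to\Oc(K)$ is regular, and Popescu's theorem \cite{Pop} applies. This use of Popescu's theorem goes back to \cite{Lem}.

\item Let $Z$ be a smooth affine variety with an $\Oc(K)$-point, and let $C\to Z$ be projective. The compact space $C_K=C(\Cb)\times_{Z(\Cb)}K$ carries the sheaf of germs of holomorphic functions on the pullback of $C$ to a neighbourhood of $K$. By relative GAGA \cite[Appendix C]{AT}, applied to polynomial polyhedra shrinking to $K$,
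$$\Pic(C_{\Oc(K)})=H^1(C_K;\Oc^\times).$$
\end{enumerate}

\section{Finite cycles and rigidity}\label{FiniteSect}

This section reduces the computation of $\Omega^*(A)$ to a problem about smooth varieties. Section \ref{MovingSubSect} contains the moving lemma, and Section \ref{RigiditySubSect} shows that nearby points of a smooth variety induce the same pullback. Section \ref{SmSubSect} combines the two.

\subsection{A moving lemma}\label{MovingSubSect}

Let $Y$ be a quasi-projective $\Cb$-scheme. For a cycle $V\to Y$, let $b(V)$ be the largest dimension of a fibre of the underlying classical morphism. Let $F_b\subset\Omega^*(Y)$ be the subgroup generated by the cycles with $b(V)\le b$.

\begin{thm}\label{MovingThm}
For every integer $n$ we have $\Omega^n(Y)\subset F_{\max(-n,0)}$. In particular, for $n\ge0$ the abelian group $\Omega^n(Y)$ is generated by finite cycles.
\end{thm}

We first treat Euler classes.

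\begin{lem}\label{EulerLem}
Let $\pi:B\to Y$ be a cycle with $b(B)\le b$, and let $\Gc$ be a vector bundle of rank $c$ on $B$. Then $\pi_!e(\Gc)\in F_{\max(b-c,0)}$.
\end{lem}
\begin{proof}
Fix an immersion $B\to\Pb^r$. Choose $a_0$ and a finite dimensional space of sections generating $\Gc(a_0)$. Put $k=\dim Y+1$, and let $a\ge a_0+k$. Multiplying the chosen sections by forms of degree $a-a_0$ gives a space of sections of $\Gc(a)$. It surjects onto the sum of the fibres at any $k$ distinct closed points.

The $k$-tuples of distinct points of $B$ lying in a common fibre of $\pi$ form a scheme of dimension at most $\dim Y+kb$. For a general section $s$, the tuples contained in $Z(s)$ therefore form a scheme of dimension at most $\dim Y+k(b-c)$. If $Z(s)\to Y$ has a fibre of dimension $d\ge1$, then
$$kd\le\dim Y+k(b-c),$$
so $d\le b-c$. Thus $\pi_!e(\Gc(a))\in F_{\max(b-c,0)}$ for all large $a$.

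Next we show that some iterated difference of the function $a\mapsto e(\Gc(a))$ vanishes. We may check this on the flag bundle of $\Gc$. There
$$e(\Gc(a))=\prod_{i=1}^cF\big(y_i,[a]_F(x)\big)$$
with $x$ and the $y_i$ nilpotent, so only finitely many monomials matter. Since $[a]_F(x)=\exp_F(a\log_Fx)$, the coefficient of each monomial is a polynomial in $a$ over $\Lb\otimes\Qb$. As $\Lb$ is torsion free, its high differences vanish in $\Lb$.

By descending induction on $a$, the class $e(\Gc)$ is an integral combination of the $e(\Gc(a))$ with $a$ large. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MovingThm}]
Let $V$ be a cycle of codimension $n$ with $b=b(V)>\max(-n,0)$. It suffices to show that $[V]\in F_{b-1}$.

Embed $V$ in $\Pb^M\times Y$, with normal bundle $\Nc_0$. A twist of $\Nc_0$ is globally generated. Hence $\Nc_0=g^*\Nc_G$ for a morphism $g:V\to G$ and a bundle $\Nc_G$, where $G$ is the product of a Grassmannian and a projective space of positive dimension. Put
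$$P=G\times\Pb^M\times Y,\qquad \Ec=\Nc_G\oplus T_G.$$
Let $N$ be the relative dimension of $P$ over $Y$. The normal bundle $\Nc$ of $V$ in $P$ has rank $c=N+n\ge1$, and it is an extension of $\Nc_0$ by $g^*T_G$. So $e(\Ec\otimes L)=e(\Nc\otimes L)$ for every line bundle $L$ on a quasi-projective derived $V$-scheme.

Let $D$ be the derived blow up of $\Pb^1\times P$ along $\infty\times V$ \cite{KR}. Its fibre over $0$ is $P$. Its fibre over $\infty$ is the sum of $B=\mathrm{Bl}_VP$ and the exceptional divisor $Q=\Pb(\Nc\oplus\Oc)$, and $B\cap Q=\Pb(\Nc)$.

Set $\Gc=\Ec(-Q)$, so that $\Gc|_Q=\Ec(1)$. The projection $\Oc(-1)\to\Nc$ is a section of $\Nc(1)$ on $Q$. Its derived zero locus is $V$, which misses $B\cap Q$. Thus $e(\Gc|_Q)$ is the class of $V$, and $e(\Gc|_{B\cap Q})=0$.

Apply (A2) to the derived zero locus of the zero section of $\Gc$. The correction term is the pushforward of a multiple of $e(\Gc|_{B\cap Q})$, so it vanishes. Writing $\pi$ for the maps to $Y$, we obtain
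$$[V]=\pi_!e(\Ec)-\pi_!e(\Gc|_B).$$
We have $b(P)\le N$ and $b(B)\le\max(N,b+c-1)$. By Lemma \ref{EulerLem}, both terms lie in $F_{\max(-n,b-1,0)}=F_{b-1}$.
\end{proof}

\begin{cor}\label{GenerationCor}
The $\Lb$-module $\Omega^*(Y)$ is generated by the classes of the connected components of $Y$ and by finite cycles of positive codimension.
\end{cor}
\begin{proof}
We may assume that $Y$ is connected. By Theorem \ref{MovingThm}, we need only treat $\alpha\in\Omega^{-d}(Y)$ with $d\ge0$, and we use induction on $d$. The class $\alpha$ is the pushforward of a class in $\Omega^0(\Pb^d\times Y)$, namely its own pushforward along a constant section. By Theorem \ref{MovingThm} that class is a combination of finite cycles $V\to\Pb^d\times Y$ of codimension $0$. Locally such a cycle is cut out in a relative affine space by as many equations as variables, with finite fibres. So it is classical, flat and lci.

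As above, the vector bundle $\Oc_V$ is pulled back from a bundle on a smooth projective variety $G$. The commutative lci algebra structures on the latter bundle form a quasi-projective $G$-scheme $S$. It is smooth, since affine local complete intersections have unobstructed deformations. The cycle $V$ is the pullback of the universal cover along a map $\Pb^d\times Y\to S$.

By (A3), $[V]$ lies in $\Zb\cdot1+\sum_{j>0}\Lb^{-j}\Omega^j(\Pb^d\times Y)$. Pushing forward gives
$$\alpha\in\Zb\cdot[\Pb^d]+\sum_{j>0}\Lb^{-j}\,\Omega^{j-d}(Y),$$
and the induction applies.
\end{proof}

\subsection{Rigidity}\label{RigiditySubSect}

Our next aim is the following statement. With finite coefficients, results of this kind are due to Suslin \cite{Sus} and Gabber \cite{Gab92}, and to Druzhinin \cite{Dru} for smooth affine pairs.

\begin{prop}\label{RigidityProp}
Let $S$ be a smooth affine variety and let $\alpha\in\Omega^*(S)$. The two pullbacks of $\alpha$ agree on some \'etale neighbourhood of the diagonal $S\to S\times S$.
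\end{prop}

The two tools in its proof will be used again in Section \ref{BanachSect}.

\begin{cons}\label{CurveCons}
Let $Z$ be a smooth affine variety and let $U\to Z\times\Ab^1$ be affine and \'etale. Let $C$ be the normalization of $Z\times\Pb^1$ in the function fields of the components of $U$. It is finite over $Z\times\Pb^1$ and contains $U$ as a dense open subset. Let $\partial C$ be the reduced complement. Choose a projective resolution $\tilde C\to C$ that is an isomorphism over $U$.

Let $R$ be an ind-smooth $\Oc(Z)$-algebra. A line bundle $L$ on $C_R$ descends to $C_T$ for some smooth affine $Z$-scheme $T$ with an $R$-point. The projection $\pi:\tilde C_T\to T$ is a projective morphism of smooth varieties. For $\gamma\in\CH^i(\tilde C)$, we let
$$\langle L,\gamma\rangle\in\CH^i(R)$$
be the image of $\pi_*(c_1(L)\cdot\gamma_T)$.

This pairing is additive in $L$. It is natural in $R$ by base change, because all the schemes $T$ are flat over $Z$. A point $u\in U(R)$ over $Z$ is a relative Cartier divisor on $C_R$, and
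$$\langle\Oc(u),\gamma\rangle=u^*(\gamma|_U).$$
Every class in $\CH^i(U)$ has the form $\gamma|_U$.
\end{cons}

\begin{lem}\label{SurjLem}
Let $R_0\to R_1$ be a homomorphism of ind-smooth rings. Suppose that
\begin{enumerate}
\item $K_0(R_0)\to K_0(R_1)$ is surjective;
\item the cokernel of $\CH^*(R_0)\to\CH^*(R_1)$ is divisible;
\item $\Omega^j(R_1)=0$ for $j\gg0$.
\end{enumerate}
Then $\Omega^*(R_0)\to\Omega^*(R_1)$ is surjective.
\end{lem}
\begin{proof}
On a smooth variety, $\CH^0$ is generated by ranks of vector bundles. For $i>0$ and $\beta\in\CH^i$, the class $(i-1)!\,\beta$ is the $i$th Chern class of an element of $K_0$ \cite[Example 15.3.1]{Ful98}. By the first assumption, the cokernel on $\CH^i$ has bounded exponent. By the second it vanishes.

The cokernel $M$ on $\Omega^*$ thus satisfies $M=\Lb^{<0}M$. Since $M$ is bounded above, it is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{RigidityProp}]
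Let $Z$ be a smooth affine variety, and let $R_r$ be the henselization of $\Oc(Z\times\Ab^r)$ along $Z\times0$. We claim that $\Omega^*(Z)\to\Omega^*(R_r)$ is bijective. Restriction to $Z\times0$ is a left inverse, so only surjectivity is in question.

Suppose first that $r=1$, and write $R=R_1$. The first and third assumptions of Lemma \ref{SurjLem} hold, since $K_0$ is invariant under henselian surjections and \'etale neighbourhoods have bounded dimension. For the second, let $U$ be an \'etale neighbourhood of $Z\times0$, and use Construction \ref{CurveCons}. There are two points of $U(R)$: the tautological point $u$, and the point $u_0$ coming from the section $Z\to U$. They agree over $Z\times0$, so $\Oc(u-u_0)$ is trivial on $C\subset C_R$.

By Gabber's base change theorem for proper schemes over henselian pairs \cite[Corollary 1]{Gab94}, the map $H^2(C_R;\mu_m)\to H^2(C;\mu_m)$ is bijective for every $m\ge1$. The Kummer sequence gives $\Oc(u-u_0)=L^{\otimes m}$ for some $L$. Hence
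$$u^*(\gamma|_U)=u_0^*(\gamma|_U)+m\langle L,\gamma\rangle.$$
This is the second assumption.

The ring $R_r$ is the henselization of $R_{r-1}[x]$ along $x$. Applying the case $r=1$ to the \'etale neighbourhoods that define $R_{r-1}$ proves the claim by induction.

Now suppose that there is an \'etale map $\varphi:S\to\Ab^r$. The map $(a,b)\mapsto(a,\varphi(b)-\varphi(a))$ makes $S\times S$, with its diagonal, an \'etale neighbourhood of $S\times0$ in $S\times\Ab^r$. The difference of the two pullbacks of $\alpha$ vanishes on the diagonal. By the claim it vanishes on the henselization, and hence on an \'etale neighbourhood.

A general $S$ is a retract of an \'etale neighbourhood of a closed embedding $S\subset\Ab^r$, by the lifting property for henselian surjections. This reduces it to the previous case.
\end{proof}

\subsection{Classes coming from smooth varieties}\label{SmSubSect}

The next definition imitates Fulton's Chow cohomology \cite{Ful75}.

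\begin{defn}
For a ring $A$, let
$$\Osm^*(A)=\colim_{\Spec A\to S}\Omega^*(S),$$
where $S$ runs through smooth affine varieties. We write $f^*\alpha\in\Osm^*(A)$ for the element given by $f\in S(A)$ and $\alpha\in\Omega^*(S)$.
\end{defn}

The indexing category is sifted, because these varieties are closed under products. So the colimit may be formed in sets, and it is an $\Lb$-algebra. The functor $\Osm^*$ commutes with filtered colimits.

\begin{prop}\label{SmProp}
Let $A$ be a ring.
\begin{enumerate}
\item The map $\Osm^*(A)\to\Omega^*(A)$ is surjective.
\item If $A'\to A$ is a henselian surjection with $A'$ ind-smooth, then $\Omega^*(A')\cong\Osm^*(A)$. In particular $\Osm^*=\Omega^*$ on ind-smooth rings.
\item If $A$ is a Banach algebra and $\alpha\in\Omega^*(S)$, the function $f\mapsto f^*\alpha\in\Osm^*(A)$ is locally constant on $S(A)$.
\end{enumerate}
\end{prop}
\begin{proof}
The generators of Corollary \ref{GenerationCor} come from smooth affine varieties. This is clear for idempotents, and follows from Lemma \ref{KanLem} for finite cycles. This proves 1.

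Given $\alpha\in\Omega^*(S)$, let $W\to S\times S$ be as in Proposition \ref{RigidityProp}. Every $f\in S(A)$ lifts to some $f'\in S(A')$, and any pair of lifts factors through $W$. So $f'^*\alpha\in\Omega^*(A')$ depends only on $f$ and $\alpha$. This defines an inverse to the evident map $\Omega^*(A')\to\Osm^*(A)$, proving 2.

For 3, the point $(f,f)$ lifts to $W(A)$. By (B1), so does $(f,g)$ for all $g$ near $f$. Then $f^*\alpha=g^*\alpha$.
\end{proof}

We deduce an analogue of the density theorem for $K_0$ \cite{Swa77}.

\begin{lem}\label{DensityLem}
Let $A$ be a Banach algebra, and suppose that $a=(a_1,\dots,a_N)$ generates a dense subalgebra. Then
$$\colim_Z\Omega^*(Z)\cong\Osm^*(A),$$
where $Z$ runs through the \'etale neighbourhoods of $a:\Spec A\to\Ab^N$. The same holds for $A=\Oc(K)$ and the coordinate functions, if $K\subset\Cb^N$ is compact and polynomially convex.
\end{lem}
\begin{proof}
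Apply Proposition \ref{SmProp}(2) to the henselization of a polynomial ring surjecting onto $A$. It shows that $\Osm^*(A)$ is the filtered colimit of the rings $\Omega^*(U)$, over \'etale neighbourhoods $(U,u)$ of points $(a,b)\in\Ab^{N+M}(A)$.

Given $(U,u)$, choose a polynomial map $q:\Ab^N\to\Ab^M$ with $q(a)$ close to $b$. By (B1), the point $(a,q(a))$ lifts to some $u'\in U(A)$ close to $u$. The preimage $Z'\subset U$ of the graph of $q$, with the point $u'$, is an \'etale neighbourhood of $a$. For a fixed $\alpha\in\Omega^*(U)$ and a good enough approximation, $u^*\alpha=u'^*\alpha$ by Proposition \ref{SmProp}(3). This proves surjectivity.

Suppose that a class on $(Z,z)$ vanishes in $\Osm^*(A)$. It then vanishes on some $(U,u)$ dominating $(Z\times\Ab^M,(z,b))$. Applying (B1) to $U\to Z\times\Ab^M$, we may take $u'$ above $(z,q(a))$. Then $(Z',u')$ dominates $(Z,z)$, and the class vanishes on $Z'$. This proves injectivity.

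The last assertion follows from (B2) by passing to the colimit.
\end{proof}

\section{Rings of continuous functions}\label{SwanSect}

We now prove the analogue of Swan's theorem. Two elements of $\Fc_n(C(X))$ are called \emph{concordant} if they are the restrictions of an element of $\Fc_n(C(X\times[0,1]))$ to the two ends.

\begin{thm}\label{SwanThm}
For every compact Hausdorff space $X$, the map
$$t:\Osm^*(C(X))\to\MU^{2*}(X)$$
is an isomorphism. If $X$ is a finite simplicial complex and $n>0$, then $V\mapsto t[V]$ is a bijection from the concordance classes in $\Fc_n(C(X))$ to $\MU^{2n}(X)$.
\end{thm}

Section \ref{TypeSubSect} identifies the concordance classes with $\MU^{2n}(X)$ by homotopy theory. Section \ref{SwanProofSubSect} compares them with algebraic cobordism.

\subsection{The homotopy type of the moduli of finite cycles}\label{TypeSubSect}

Let $r$ denote Betti realization of presheaves of spaces on smooth affine varieties. It preserves colimits and finite products, sends $S$ to $S(\Cb)$, and inverts both motivic and \'etale-local equivalences \cite{DI}. The following proposition extends to $\MGL$ the known realization of motivic Eilenberg--MacLane spaces \cite{Voe}.

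\begin{prop}\label{TypeProp}
For $n>0$ there is an equivalence $r\Fc_n\simeq\uMU_{2n}$, compatible with sums. For every smooth affine $S$ and every map $S\to\Fc_n$, the resulting class in $\MU^{2n}(S(\Cb))$ lies in $t(\Omega^n(S))$.
\end{prop}
\begin{proof}
We use $r$ also for motivic $S^1$-spectra, and $R$ for the realization of motivic spectra. Let $\omega^\infty E$ be the underlying $S^1$-spectrum of a motivic spectrum $E$. The counit of $\mathbb G_m$-stabilization gives a map
$$\eta_E:r\omega^\infty E\to RE,$$
whose source and target are exact in $E$.

The spaces of a connective $S^1$-spectrum $T$ are motivically equivalent to the iterated bar constructions on $\Omega^\infty T$. Since $r$ commutes with bar constructions, $rT$ is connective and $r\Omega^\infty T\simeq\Omega^\infty rT$. By Theorem \ref{EHKSYThm}, it therefore suffices to show that $\eta_E$ is an equivalence for $E=\Sigma^{2n,n}\MGL$. The last assertion then follows from Lemma \ref{RealLem}, because the class in question is the realization of a class in $\MGL^{2n,n}(S)$.

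By \cite{Hoy,Spi}, the motivic spectrum $H\Zb$ is the quotient of $\MGL$ by polynomial generators of $\Lb$. So $RH\Zb$ is the usual Eilenberg--MacLane spectrum. Moreover, the $q$th slice of $\MGL$ is $\Sigma^{2q,q}H\Zb\otimes\Lb^{-q}$, and the effective cover $f_q\MGL$ is a colimit of spectra $\Sigma^{2j,j}\MGL$ with $j\ge q$. The source and target of $\eta$ are thus $q$-connective on $\Sigma^{2n,n}f_q\MGL$. We are reduced to $E_q=\Sigma^{2q,q}H\Zb$ with $q\ge0$.

The unit map $S^{2q,q}\to\Omega^\infty E_q$ shows that $\eta_{E_q}$ is surjective on $\pi_{2q}$. The motivic complex $\Zb/m(q)$ is \'etale-locally equivalent to the constant sheaf $\mu_m^{\otimes q}$ \cite[Theorem 10.2]{MVW}. So the only homotopy group of $r\omega^\infty E_q/m$ is $\Zb/m$ in degree $2q$. Hence $\eta_{E_q}$ is an equivalence modulo every $m$.

Rationally, $\bigoplus_{q\ge0}\omega^\infty E_q$ is the $S^1$-spectrum of algebraic $K$-theory \cite{Rio}. This spectrum is connective, and its zeroth space is $\Zb\times BGL$ \cite{MV}. The realization of the sum therefore has one copy of $\Qb$ in each even degree $\ge0$, and no other rational homotopy. The $q$th summand accounts for the copy in degree $2q$. So each $\eta_{E_q}$ is also a rational equivalence.
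\end{proof}

\begin{prop}\label{ConcordanceProp}
Let $X$ be a finite simplicial complex. The monoid of concordance classes in $\Fc_n(C(X))$ is isomorphic to $[X,r\Fc_n]$. The cycle obtained from maps $X\to S(\Cb)$ and $S\to\Fc_n$ corresponds to the composite $X\to S(\Cb)\to r\Fc_n$.
\end{prop}
\begin{proof}
For a functor $\Gc$ from rings to spaces, let $\Gc\langle X\rangle$ be the geometric realization of the simplicial space $\Gc(C(X\times\Delta^\bullet))$. This is homotopy invariant in $X$. Restriction to the simplices $\sigma$ of $X$ gives a map
\begin{equation}\label{CoassemblyEq}
\Gc\langle X\rangle\to\lim_\sigma\Gc\langle\sigma\rangle\simeq\Map(X,\Gc\langle pt\rangle),
\end{equation}
natural in $\Gc$. If $\Gc$ is a smooth affine variety $S$, both sides are $\Map(X,S(\Cb))$. By Lemma \ref{KanLem}, $\Fc=\Fc_n$ is the colimit of the smooth affine varieties mapping to it. Hence $\Fc\langle pt\rangle\simeq r\Fc$.

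By Lemma \ref{KanLem} and the Tietze extension theorem, $\Fc(C(-))$ takes unions of two closed subsets to fibre products. In particular concordance is an equivalence relation, and $\pi_0\Fc\langle X\rangle$ is the set of concordance classes. It remains to show that \eqref{CoassemblyEq} is an equivalence for $\Fc$.

Let $X_0\subset X$ be a subcomplex. The relative horn maps of the restriction $\Fc(C(X\times\Delta^\bullet))\to\Fc(C(X_0\times\Delta^\bullet))$ are
$$\Fc\big(C(X\times\Delta^k)\big)\to\Fc\big(C(X\times\Lambda^k_j\cup X_0\times\Delta^k)\big).$$
They have sections, because the smaller space is a retract of the larger. The restriction is thus a Kan fibration of simplicial spaces. Geometric realization preserves fibre products along such maps \cite[Section A.5.4]{SAG}. So $\Fc\langle-\rangle$ takes unions of two subcomplexes to fibre products, and induction on the simplices finishes the proof.
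\end{proof}

\subsection{Proof of Theorem \ref{SwanThm}}\label{SwanProofSubSect}

\begin{proof}
\emph{Step 1: finite complexes, positive degrees.} Let $n>0$. The cycle class on smooth affine varieties and Lemma \ref{KanLem} give an additive map
$$\pi_0\Fc_n(C(X))=\colim_S\pi_0\Fc_n(S)\to\Osm^n(C(X)).$$
A concordance is pulled back along a map $X\times[0,1]\to S(\Cb)$, that is, along a path in $S(C(X))$. By Proposition \ref{SmProp}(3), its two ends have the same class. Writing $G$ for the monoid of concordance classes, we get homomorphisms
$$G\to\Osm^n(C(X))\xrightarrow{\ t\ }\MU^{2n}(X).$$

By Propositions \ref{TypeProp} and \ref{ConcordanceProp}, $G$ is a group isomorphic to $\MU^{2n}(X)$. The first map is then surjective by Theorem \ref{MovingThm}.

Every element of $G$ comes from some $S$. So the same two propositions show that every class in $\MU^{2n}(X)$ is the pullback of a class in $t(\Omega^n(S))$ along a map $X\to S(\Cb)$. Hence the second map is surjective too.

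The composite is a surjection between isomorphic finitely generated abelian groups. It is therefore bijective, and so are both maps.

\emph{Step 2: finite complexes, degrees $n\le0$.} We may assume that $X$ is connected. We use Wilson's theorem \cite{Wil,RW}: for every $j$, the integral homology of the identity component of $\uMU_{2j}$ is free and concentrated in even degrees. These components are simply connected and of finite type, so they have CW structures with finite skeleta and only even cells. The reduced cobordism of such a skeleton is a free $\Lb$-module on classes of positive degree.

Every reduced class in $\MU^{2n}(X)$ is pulled back from a skeleton. It is thus an $\Lb$-linear combination of classes of positive degree, and $t$ is surjective by Step 1.

Now let $\alpha\in\Osm^n(C(X))$ satisfy $t(\alpha)=0$. By (A3), $\alpha=a+\sum a_i\alpha_i$ with $a,a_i\in\Lb$ and $\alpha_i$ of degree $n_i>0$. Restriction to a point gives $a=0$. The classes $t(\alpha_i)$ define a map $f:X\to E$ to a skeleton of $\prod_i\uMU_{2n_i}$. Let $x_i$ be the tautological classes on $E$, so that $f^*x_i=t(\alpha_i)$.

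The reduced cobordism of $E$ is free, so $f^*$ lifts to a graded $\Lb$-linear map
$$\lambda:\widetilde{\MU}{}^{2*}(E)\to\Osm^*(C(X)),\qquad t\lambda=f^*.$$
By Step 1, $\lambda(x_i)=\alpha_i$. Hence $\alpha=\lambda(y)$ with $y=\sum a_ix_i$.

The class $y$ defines a map $g:E\to E'$ to a high skeleton of the identity component of $\uMU_{2n}$. Since $f^*y=t(\alpha)=0$, the composite $gf$ is null-homotopic. Write $y=\sum b_jg^*z_j$ with $b_j\in\Lb$ and $z_j$ of positive degree. Then $t\lambda(g^*z_j)=(gf)^*z_j=0$, so $\lambda(g^*z_j)=0$ by Step 1. Thus $\alpha=0$.

\emph{Step 3: compact spaces.} Every class in $\MU^{2n}(X)$ is pulled back from a finite complex, so $t$ is surjective.

Suppose that $t(f^*\alpha)=0$, where $f:X\to S(\Cb)$ and $\alpha\in\Omega^n(S)$. Choose a finite subcomplex $X_0$ of a triangulation of $S(\Cb)$ that contains $f(X)$. Embed $X$ in some $X_0\times[0,1]^J$ over $X_0$. Then $X$ is the cofiltered limit of compact polyhedral neighbourhoods of its projections to finite subproducts. The class $t(\alpha)$ vanishes on one of these polyhedra $X'$. By Steps 1 and 2, $\alpha$ vanishes in $\Osm^n(C(X'))$. Hence $f^*\alpha=0$.
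\end{proof}

\section{Banach algebras and applications}\label{BanachSect}

We can now turn to the main theorem.

\begin{thm}\label{MainThm}
Let $A$ be a commutative complex Banach algebra with maximal ideal space $X$. Then both maps
$$\Osm^*(A)\to\Omega^*(A)\xrightarrow{\ t\ }\MU^{2*}(X)$$
are isomorphisms of graded $\Lb$-algebras.
\end{thm}

Section \ref{GraphSubSect} proves the Oka principle that we need. Section \ref{MainProofSubSect} deduces the theorem, and Section \ref{AppSubSect} draws consequences.

\subsection{Adjoining a continuous function}\label{GraphSubSect}

\begin{prop}\label{GraphProp}
Let $K\subset\Cb^N$ be compact and polynomially convex. Let $\psi:K\to\Cb$ be a continuous function whose graph $\Gamma\subset\Cb^{N+1}$ is polynomially convex. Then
$$\Omega^*(\Oc(K))\to\Omega^*(\Oc(\Gamma))$$
is an isomorphism.
\end{prop}

An \'etale neighbourhood of $\Gamma$ is a relative curve with a continuous section over $K$. We shall replace this section by an algebraic line bundle, using the following form of the Lefschetz theorem on $(1,1)$-classes.

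\begin{lem}\label{LefschetzLem}
Let $Z$, $C$ and $\partial C$ be as in Construction \ref{CurveCons}. Let $K$ be a compact polynomially convex set, and fix a point of $Z(\Oc(K))$.
\begin{enumerate}
\item A class in $H^2(C_K;\Zb)$ that vanishes on $(\partial C)_K$ is the first Chern class of a line bundle on $C_{\Oc(K)}$ that is trivial on $(\partial C)_{\Oc(K)}$.
\item The kernel of $c_1:\Pic(C_{\Oc(K)})\to H^2(C_K;\Zb)$ is divisible.
\end{enumerate}
\end{lem}
\begin{proof}
By (B4) we may work with holomorphic line bundles. The exponential sequence shows that the kernel of $c_1$ is a quotient of the vector space $H^1(C_K;\Oc)$. This proves 2.

Let $\Ic$ be the ideal sheaf of $\partial C$ on $C_K$. The space $C_K$ is finite over $K\times\Pb^1$. Cover $\Pb^1$ by two closed discs meeting in a circle. Their preimages in $C_K$, and the preimage of the circle, have bases of Stein neighbourhoods. Cartan's Theorem B and the Mayer--Vietoris sequence give $H^2(C_K;\Ic)=0$.

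Let $j$ be the inclusion of $C_K\setminus(\partial C)_K$, and let $\Oc^\times_\partial$ be the kernel of $\Oc^\times\to(\Oc/\Ic)^\times$. The exponential gives an exact sequence
$$0\to j_!\Zb\to\Ic\to\Oc^\times_\partial\to1.$$
Hence $H^1(C_K;\Oc^\times_\partial)\to H^2(C_K,(\partial C)_K;\Zb)$ is surjective, which proves 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{GraphProp}]
By (B3), Proposition \ref{SmProp}(2) and Lemma \ref{DensityLem}, the two rings are the filtered colimits of $\Omega^*$ over the \'etale neighbourhoods of $K$ and of $\Gamma$. In particular they vanish in degrees above $N+1$.

Let $Z$ be an \'etale neighbourhood of $K$, and let $U$ be one of $\Gamma$ that dominates $Z\times\Ab^1$. Use the notation of Construction \ref{CurveCons}, and write $(z,w)$ for the coordinates on $\Cb^N\times\Cb$.

The given section over $\Gamma$ is a continuous section $s:K\to C_K$ with image in $U$. Near $s(K)$, the zero set of the function $w-\psi(z)$ is exactly $s(K)$. Use this function as transition function between a small neighbourhood of $s(K)$ and the complement of $s(K)$. This gives the topological line bundle $L_s$ of the divisor $s(K)$, which is trivial on $(\partial C)_K$. By Lemma \ref{LefschetzLem}(1), there is a line bundle $L$ on $C_{\Oc(K)}$ that is topologically isomorphic to $L_s$ and trivial on $(\partial C)_{\Oc(K)}$.

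\emph{Surjectivity.} We check the assumptions of Lemma \ref{SurjLem}. The first follows from (B2), since $\Gamma\to K$ is a homeomorphism. The third was noted above.

For the second, let $u\in U(\Oc(\Gamma))$ be the given point. The divisor $u$ on $C_{\Oc(\Gamma)}$ has local equation $w-w'$, where $w'$ is the last coordinate on the base. On $\Gamma$ we have $w'=\psi(z)$. So under the homeomorphism $C_\Gamma\cong C_K$, the bundle $\Oc(u)$ becomes $L_s$.

By Lemma \ref{LefschetzLem}(2), applied to $\Gamma$, we have $\Oc(u)=L\otimes M^{\otimes m}$ for any $m\ge1$ and a suitable $M$. Therefore
$$u^*(\gamma|_U)=\langle L,\gamma\rangle+m\langle M,\gamma\rangle\qquad\text{for all }\gamma\in\CH^*(\tilde C).$$
The first term on the right comes from $\CH^*(\Oc(K))$. As $U$ and $\gamma$ vary, the left side runs through all of $\CH^*(\Oc(\Gamma))$. Thus the cokernel is divisible.

\emph{Injectivity.} An element of the kernel is represented by a class $\alpha\in\Omega^*(Z)$ that vanishes on $U$, for suitable $Z$ and $U$. By (B3), the bundle $L$ and its trivialization descend to a smooth affine $Z$-scheme $T$ with an $\Oc(K)$-point. Discard the components of $T$ that do not meet the image of $K$. Let $\pi:\tilde C_T\to T$ be the projection, and put
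$$\epsilon=\pi_!e(L)\in\Omega^0(T).$$

By (A3), the pullback of $\alpha$ to $\tilde C$ is a combination of classes of smooth varieties $W$ mapping to $\tilde C\setminus U$. Each $W\to C$ factors through $\partial C$, so $L$ is trivial on $W_T$. The projection formula gives
$$\epsilon\cdot\alpha_T=\pi_!\big(e(L)\cdot\pi^*\alpha_T\big)=0.$$

It remains to see that $\epsilon$ is a unit. Its image in $\CH^0(T)$ is the degree of $L$ on a general fibre over each component of $T$. Extend $\psi$, the section $s$ and the isomorphism $L\cong L_s$ continuously over a small open neighbourhood of $K$ in $\Cb^N$. This neighbourhood maps to $T$ and meets every component, and its map to $Z$ is a local isomorphism. Over a general point $z$ of it, the fibre of $C$ is a smooth curve and equals the fibre of $\tilde C$. On this curve $L$ is topologically $\Oc(s(z))$, so it has degree one. By (A3), $\epsilon-1$ is nilpotent. Hence $\alpha_T=0$, and $\alpha$ vanishes in $\Omega^*(\Oc(K))$.
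\end{proof}

\subsection{Proof of the main theorem}\label{MainProofSubSect}

\begin{proof}[Proof of Theorem \ref{MainThm}]
By Proposition \ref{SmProp}(1), it suffices to prove that the composite $\Osm^*(A)\to\MU^{2*}(X)$ is bijective.

We first treat the ring $\Oc(K)$, for $K\subset\Cb^N$ compact and polynomially convex. For $0\le j\le N$, put
$$K_j=\{(z,\bar z_1,\dots,\bar z_j):z\in K\}\subset\Cb^{N+j}.$$
This set is the intersection of $K\times\Cb^j$ with a compact convex subset of a real linear subspace, so it is polynomially convex. Each $K_{j+1}$ is a graph over $K_j$. Proposition \ref{GraphProp} gives
$$\Omega^*(\Oc(K))\cong\Omega^*(\Oc(K_N)).$$

By the Stone--Weierstrass theorem, polynomials are dense in $C(K_N)$. Lemma \ref{DensityLem} thus identifies both $\Omega^*(\Oc(K_N))$ and $\Osm^*(C(K_N))$ with the colimit over the \'etale neighbourhoods of $K_N$. By Theorem \ref{SwanThm},
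\begin{equation}\label{GermEq}
t:\Osm^*(\Oc(K))\xrightarrow{\ \cong\ }\MU^{2*}(K).
\end{equation}

Next suppose that $a=(a_1,\dots,a_N)$ generates a dense subalgebra of $A$. Then $X=K$ is polynomially convex, and we have the functional calculus $\Oc(K)\to A$. In view of \eqref{GermEq}, it is enough to show that $\Osm^*(\Oc(K))\to\Osm^*(A)$ is surjective.

By Lemma \ref{DensityLem}, every class in $\Osm^*(A)$ comes from an \'etale neighbourhood $(Z,z)$ of $a$. The Gelfand transform of $z$ is a continuous section over $K$, so it defines a point of $Z(\Oc(K))$. Let $z'$ be the image of that point in $Z(A)$. The lifts $z$ and $z'$ of $a$ agree at every maximal ideal. Since $Z\to\Ab^N$ is \'etale and separated, they are equal. So the class comes from $\Oc(K)$.

Finally, an arbitrary $A$ is the filtered union of the closures $A_I$ of the subalgebras generated by finite subsets $I$. A character of $A$ is a compatible family of characters of the $A_I$. So $X$ is the cofiltered limit of their maximal ideal spaces, and the theorem follows by passing to the colimit.
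\end{proof}

\subsection{Chow cohomology and other applications}\label{AppSubSect}

Annala's Chow cohomology of a ring $A$ is $\Zb\otimes_\Lb\Omega^*(A)$. Fulton's is the colimit of $\CH^*(S)$ over maps from $\Spec A$ to smooth varieties. By Jouanolou's device one may take $S$ affine, so Fulton's ring is $\Zb\otimes_\Lb\Osm^*(A)$. Theorem \ref{MainThm} therefore has the following consequence.

\begin{cor}\label{ChowCor}
Let $A$ be a commutative complex Banach algebra with maximal ideal space $X$. Both Chow cohomology rings of $A$ are isomorphic to $\Zb\otimes_\Lb\MU^{2*}(X)$. \qed
\end{cor}

Already for finite complexes, the map from this ring to $H^{2*}(X;\Zb)$ need be neither surjective \cite{AH} nor injective \cite{Tot}. So the classical isomorphism $\Pic(A)\cong H^2(X;\Zb)$ extends to higher codimension only after cohomology is replaced by Totaro's ring.

The case $A=C(X)$ can be stated without mentioning Banach algebras. Let $h$ be any contravariant functor from compact Hausdorff spaces to sets. A \emph{cycle class in degree $n$ with values in $h$} assigns an element of $h(X)$ to every smooth affine $S$, every $\beta\in\CH^n(S)$ and every continuous map $X\to S(\Cb)$. The assignment is required to be compatible with pullback in $S$ and in $X$.

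\begin{cor}\label{TotaroCor}
Every such cycle class is the composite of Totaro's cycle class with a unique natural transformation $\big(\Zb\otimes_\Lb\MU^{2*}(-)\big)^{2n}\to h$.
\end{cor}
\begin{proof}
A cycle class is the same as a natural transformation to $h$ from the functor $X\mapsto\colim_{X\to S(\Cb)}\CH^n(S)$. Corollary \ref{ChowCor} identifies this functor.
\end{proof}

Other cohomology theories of the maximal ideal space can also be read off from the algebra.

\begin{cor}
Let $E$ be an even Landweber exact spectrum, such as $BP$ or an elliptic cohomology theory of that kind. For $A$ and $X$ as above,
$$E^{2*}(X)\cong E^{2*}(pt)\otimes_\Lb\Omega^*(A).$$
\end{cor}
\begin{proof}
The formula $E^{2*}(X)=E^{2*}(pt)\otimes_\Lb\MU^{2*}(X)$ holds for finite complexes by exactness, and for compact spaces by continuity. Now apply Theorem \ref{MainThm}.
\end{proof}

Our arguments use complex scalars throughout, which leaves the following open.

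\begin{quest}
Let $A$ be a commutative real Banach algebra. Is $\Omega^n(A)$ the Real cobordism group, in degree $n$ times the regular representation, of its space of complex characters with the conjugation action?
\end{quest}

\end{document}
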